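\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H^{m-2}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Bb}{\mathbf B}
\newcommand{\Cb}{\mathbf C}
\newcommand{\pb}{\mathbf p}
\newcommand{\X}{\mathcal X}

\title{Generic negligibility of reduced singularities of area-minimizing currents in high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

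\begin{document}

\begin{abstract}
Let $m\ge3$. We prove that, for a generic $C^k$ metric on a manifold whose dimension is large in terms of $m$ and $k$, the singular points of density less than three of every $m$-dimensional area-minimizing integral current form an $\Hm$-null set. This includes branch points of all orders. More generally, for every $Q$ and in sufficiently high codimension, the same holds for the singular points of density $Q$ whose blow-ups have no repeated sheets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The interior singular set of an $m$-dimensional area-minimizing integral current has dimension at most $m-2$ \cite{Alm,DS3}, and it is countably $(m-2)$-rectifiable \cite{DSk1,DSk2,DMS,KW3,KW4}. Caldini and Skorobogatova \cite{CS} proved that the flat singular points of locally highest density have locally finite $\Hm$ measure. This measure can be positive, as the example $\{w^2=z^3\}\times\R^{m-2}$ shows.

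Yau and White asked whether singularities survive a generic perturbation of the ambient metric; see \cite[Problem 5.16]{Br} and the account in \cite{Liu3}. In higher codimension the first thing to decide is whether the stratum of dimension $m-2$, which contains the classical branch points, survives. We show that in high codimension it does not, except possibly at points where a blow-up has repeated sheets.

\begin{assumption}\label{a:main}
Let $m\ge3$, $n\ge2$ and $k\ge4$ be integers. Let $\Sigma$ be a closed smooth manifold of dimension $m+n$, let $\mathscr G^k$ be the space of $C^k$ Riemannian metrics on $\Sigma$, and let $g\in\mathscr G^k$. Let $T$ be an $m$-dimensional integral current in an open subset of $\Sigma$, without boundary there and locally area-minimizing for $g$.
\end{assumption}

We write $\Theta(T,p)$ for the density and $\Sing(T)$ for the singular set. The set of singular points having a plane of multiplicity $Q$ as a tangent cone is $\mathfrak F_Q(T)$. For $p\in\mathfrak F_Q(T)$ we denote by $\mathrm I(T,p)$ the singularity degree of \cite{DSk1}. It is the common homogeneity of the \emph{fine blow-ups} at $p$, which are nonzero, average-free, Dir-minimizing $Q$-valued functions.

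\begin{theorem}\label{t:two}
There is $n_0=n_0(m,k)$ with the following property. If $n\ge n_0$, there is a dense $G_\delta$ set $\mathscr R\subset\mathscr G^k$ such that, for every $g\in\mathscr R$ and every $T$ as in Assumption \ref{a:main},
\[
\Hm\big(\Sing(T)\cap\{\Theta(T,\cdot)<3\}\big)=0 .
\]
In particular, the whole singular set is $\Hm$-null in a neighborhood of every point of density two.
\end{theorem}

No boundary or homology class is fixed here: one metric works for all local minimizers at once. Theorem \ref{t:two} is the case $Q=2$ of a statement for arbitrary multiplicity.

\begin{definition}
A singular point $p$ of density $Q$ is \emph{reduced} if one of the following holds.
\begin{itemize}
\item[(i)] The tangent cone at $p$ is unique and is a sum of $Q$ distinct planes.
\item[(ii)] $p\in\mathfrak F_Q(T)$, $\mathrm I(T,p)>1$, and every fine blow-up at $p$ takes $Q$ distinct values almost everywhere.
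\end{itemize}
\end{definition}

\begin{theorem}\label{t:main}
There is a dense $G_\delta$ set $\mathscr R\subset\mathscr G^k$, and for every $Q\ge2$ there is $n_0=n_0(m,k,Q)$, such that the following holds. If $n\ge n_0$, $g\in\mathscr R$, and $T$ is as in Assumption \ref{a:main}, then the set of reduced singular points of $T$ of density $Q$ is $\Hm$-null.
\end{theorem}

\begin{corollary}\label{c:classical}
Under the hypotheses of Theorem \ref{t:main}, consider the points $p\in\mathfrak F_Q(T)$ for which $\mathrm I(T,p)$ is a rational number whose denominator, in lowest terms, is at least $\max\{2,Q-1\}$. These points form an $\Hm$-null set.
\end{corollary}

The denominator equals $Q$ at the points modelled on $w^Q=z^j$ with $j$ and $Q$ coprime. These include the classical branch points of \cite{KW3,KW4}.

\begin{remark}\label{r:limits}
These results do not settle the generic regularity problem, nor the question raised in \cite{CS} of bounding the measure of the whole singular set for a given metric. Blow-ups with repeated sheets are not covered, because our proof of Lemma \ref{l:scales} does not apply to them. Moreover $n_0$ grows with $k$, so we obtain nothing in low codimension or in the $C^\infty$ topology. On the other hand, $n_0$ does not depend on the singularity degree, and no regularity of the singular set is assumed.
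\end{remark}

\subsection{Previous literature}

Generic smoothness is known for minimizing hypersurfaces of dimension at most ten \cite{HS,Sm,CMSW}, and for two-dimensional minimizing cycles of any codimension \cite{Wh}. Liu showed that it fails for many larger dimensions and codimensions \cite{Liu2,Liu3}. His persistent singular sets have codimension at least three in the current. We know of no published generic improvement of Almgren's bound for integral currents with $m\ge3$ and $n\ge2$.

The finest description of the top stratum is due to Krummel and Wickramasekera \cite{KW3,KW4}. In Euclidean space they obtain an asymptotic normal form at almost every branch point. They also obtain a parametrization by a disk when the denominator above is $Q$ and the branch set has no gaps. Gaps do occur in smooth metrics, where the singular set can be a Cantor set of positive $\Hm$ measure \cite{Liu1}. Thus there is in general no parametrization to which a transversality argument like that of \cite{Wh} could be applied.

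\subsection{Overview of the proof}

Near almost every reduced point, the intrinsic geometry of $T$ resembles $\R^{m-2}\times\mathcal C$, where $\mathcal C$ is a $Q$-sheeted covering of the punctured plane. Solutions of $\Delta w=f$ on this space are usually not Lipschitz. They either contain a term of order $|z|^\beta$ with $0<\beta\le\frac12$, or have different limits on different sheets. The coordinate functions of $T$ solve equations of this kind and \emph{are} Lipschitz. A small oscillation of the metric at scale $r$ ought to contradict this.

The obstacle is the unknown geometry of $T$ in the gaps of the singular set. Its effect on the coordinates may be far larger than that of any $C^k$-small oscillation. We do not try to bound this effect. Instead we use the fact that all coordinates are governed by the \emph{same scalar} operator, and show that the effect is confined to a subspace of the target whose dimension does not depend on $n$. For large $n$ some direction is left in which only the oscillation is visible, and there we reach a contradiction.

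Several ingredients have precedents. Oscillatory perturbations were used to destroy all local solutions of an equation in \cite{Ni,JT}. Bounding the effective codimension of a minimal variety by counting harmonic functions goes back to \cite{CM}. Lemma \ref{l:scales} is a blow-up argument in the manner of \cite{Si}, and comparison with exact minimal graphs is used systematically in \cite{BDF}.

Section \ref{s:prelim} defines $\mathscr R$ and recalls known results. Section \ref{s:graphs} approximates $T$ by minimal graphs, and Section \ref{s:laplace} studies the Laplacian of $T$. Section \ref{s:flat} produces the special direction, and Section \ref{s:proof} concludes.

\section{Setup and preliminary results}\label{s:prelim}

\subsection{The residual set}

Cover $\Sigma$ by finitely many smooth charts $U$, each of which extends past $\overline U$. Let $\mathscr T$ be the countable set of finite sums $\gamma(X)=\sum_a\cos(\theta_a\cdot X)$ with $\theta_a\in\mathbb Q^{m+n}$. For $\gamma\in\mathscr T$ and $i\in\mathbb N$, let $\mathscr O(U,\gamma,i)$ consist of the metrics $g$ for which there are $\varrho\in(0,1/i)$ and a smooth metric $g_0$ on $\overline U$ with
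\begin{equation}\label{e:rough}
\|g_0\|_{C^i(U)}<\varrho^{-1/i},\qquad
\big\|e^{-2\varrho^{k+1}\gamma(\cdot/\varrho)}g-g_0\big\|_{C^k(U)}<\varrho^i .
\end{equation}
This set is open. It is also dense. Indeed, if $g_0$ is smooth on $\Sigma$ and $\zeta$ is a cut-off equal to $1$ on $U$, then $\exp(2\zeta\varrho^{k+1}\gamma(\cdot/\varrho))g_0$ belongs to it for small $\varrho$ and tends to $g_0$ in $C^k$. We let $\mathscr R$ be the intersection of all these sets.

\subsection{Fine blow-ups}

By Nash's theorem $(\Sigma,g)$ has a $C^4$ isometric embedding in a Euclidean space, so the regularity theory applies to $T$. \emph{Adapted coordinates} at $p$ are obtained from a chart by an affine map which sends $p$ to $0$ and makes $g(0)$ Euclidean. If $T$ has a unique tangent plane $\pi$ at $p$, we also write $X=(x,y)\in\R^m\times\R^n$ with $\pi=\{y=0\}$. We then set $\pb(X)=x$ and $\Cb_s=\{|x|<s,\ |y|<s\}$. Geodesic balls are denoted by $\Bb_s(p)$, and balls in $\R^m$ by $B_s$.

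Consider the slice over $x$ of the restriction of $T$ to $\{|y|\le|x|\}$. If it is a sum of $Q$ unit masses, let $\mathring f(x)$ be this $Q$-point minus its barycenter. Otherwise let $\mathring f(x)=Q\llbracket0\rrbracket$.

\begin{theorem}[\cite{DS3,DSk1,DSk2,DMS}]\label{t:known}
Let $T$ be as in Assumption \ref{a:main}.
\begin{itemize}
\item[(a)] $\Sing(T)$ is countably $(m-2)$-rectifiable. At $\Hm$-a.e.\ singular point the tangent cone is unique and is a sum of planes with integer multiplicities. If there are several planes, any two of them meet in the same $(m-2)$-dimensional subspace, the spine.
\item[(b)] $\mathrm I(T,p)>1$ for $\Hm$-a.e.\ $p\in\mathfrak F_Q(T)$.
\item[(c)] Let $p\in\mathfrak F_Q(T)$ with $\alpha=\mathrm I(T,p)>1$. The tangent plane is unique, and $|y|\le C|x|^{1+\mu}$ on $\spt T$ near $p$ for some $\mu\in(0,1)$. Every sequence $s_j\downarrow0$ has a subsequence along which, for suitable $\mathbf h_j>0$, the maps $\mathring f(s_j\cdot)/\mathbf h_j$ converge in measure on $B_1$ to a fine blow-up. Every fine blow-up is $\alpha$-homogeneous.
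\end{itemize}
\end{theorem}

Part (c) is \cite[Theorem 6.2]{DS3} together with \cite[Theorem 2.10]{DSk1}, written in coordinates. In those papers $T$ agrees, up to mass $o(s_j^m)$, with the graph of a normal approximation $N$ over a center manifold. Both $\operatorname{Lip}(N)$ and the slope of the center manifold tend to zero. Hence passing from normal fibers to the fibers of $\pb$ changes the average-free part by $o(|N|)$.

For $p$ as in (c), let $h(p,s)$ be a median of $|\mathring f|$ on $B_s$. The modulus of a fine blow-up is continuous and almost everywhere positive \cite{DSQ}, so it has a unique median, which is positive. Therefore $h(p,\theta s)/h(p,s)\to\theta^\alpha$ as $s\to0$, locally uniformly in $\theta>0$. For every $\varepsilon>0$ and all small $s\le s'$ we obtain
\begin{equation}\label{e:potter}
C^{-1}(s/s')^{\alpha+\varepsilon}\le h(p,s)/h(p,s')\le C(s/s')^{\alpha-\varepsilon}.
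\end{equation}
Identifying a fine blow-up with its positive multiples, we may take $\mathbf h_j=h(p,s_j)$ in (c). The convergence then holds locally on all of $\pi$.

\subsection{Calculus on $T$}

Let $\nabla$ be the gradient along $T$. Let $P=\sum_ie_i\otimes e_i$, where $(e_i)$ is a $g$-orthonormal basis of the tangent plane. For an ambient $C^2$ function $w$ put $\Delta w=\Hess_gw:P$. Stationarity gives
\[
\int\zeta\,\Delta w\,d\|T\|=-\int\langle\nabla\zeta,\nabla w\rangle\,d\|T\|
\]
for compactly supported $\zeta$. With $2^*=\frac{2m}{m-2}$ and $2_*=\frac{2m}{m+2}$, set
\begin{gather*}
\|w\|_{p,s}=\Big(s^{-m}\!\int_{\Bb_s(p)}|w|^2d\|T\|\Big)^{1/2},\qquad
\osc_{p,s}w=\inf_{c\in\R}\|w-c\|_{p,s},\\
[f]_{p,s}=s^2\Big(s^{-m}\!\int_{\Bb_s(p)}|f|^{2_*}d\|T\|\Big)^{1/2_*}.
\end{gather*}
The Caccioppoli and Michael--Simon \cite{MS} inequalities give, for small $s$,
\begin{equation}\label{e:cacc}
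s\|\nabla w\|_{p,s}+\Big(s^{-m}\!\int_{\Bb_s(p)}|w|^{2^*}d\|T\|\Big)^{1/2^*}
\le C\big(\|w\|_{p,2s}+[\Delta w]_{p,2s}\big).
\end{equation}
We also use the standard fact \cite{AK} that $x\mapsto\langle T,\pb,x\rangle(w)$ has total variation at most $C\int|\nabla w|\,d\|T\|$. We call this the \emph{$BV$ estimate}.

Suppose that the graph $M$ of a function $\varphi$ of small slope is $g$-minimal, and put $Y=y-\varphi(x)$. In the coordinates $(x,Y)$, let $\hat P$ be the tensor $P$ of $M$ at $(x,0)$. The quantity $|\nabla Y|$ is comparable to the distance of the tangent plane of $T$ from the horizontal one. Hence
\begin{equation}\label{e:Y}
\begin{gathered}
|P-\hat P|\le C(|Y|+|\nabla Y|),\\
\Delta Y=\Hess_gY(x,Y):P-\Hess_gY(x,0):\hat P .
\end{gathered}
\end{equation}
Thus $|\Delta Y|\le C(|Y|+|\nabla Y|)$, with a constant that tends to zero as $g$ and $M$ become flat. Caccioppoli's inequality and Moser iteration yield
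\begin{equation}\label{e:moser}
\sup_{\spt T\cap\Bb_s(p)}|Y|+s\|\nabla Y\|_{p,s}\le C\|Y\|_{p,2s}.
\end{equation}

\section{Approximation by minimal graphs}\label{s:graphs}

We first adjust a minimal graph so that it matches the average of the sheets up to a quadratic error.

\begin{lemma}\label{l:center}
Suppose that $g$ is $\varepsilon_0$-close to the Euclidean metric in $C^4(\Cb_4)$, that $\pb_\sharp T=Q\llbracket B_4\rrbracket$, and that $\|T\|(\Cb_4)\le(Q+1)|B_4|$. Let $\varphi$ have minimal graph, with $\|\varphi\|_{C^4(B_4)}\le\varepsilon_0$ and $|y-\varphi(x)|\le H\le\varepsilon_0$ on $\spt T$. If $\varepsilon_0$ is small, there is $\varphi'$ on $B_1$ with minimal graph such that $\|\varphi'-\varphi\|_{C^2}\le CH$ and
\begin{equation}\label{e:center}
\Big|\int(y-\varphi'(x))\cdot\psi(x)\,d\|T\|\Big|\le CH^2\|\psi\|_{C^1}
\qquad\text{for all }\psi\in C^1_c(B_1;\R^n).
\end{equation}
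\end{lemma}

\begin{proof}
Expanding \eqref{e:Y} gives
\[
\Delta Y=\mathsf B_0(x)Y+\sum_i\mathsf B_i(x)\langle\nabla Y,\nabla x^i\rangle+O(|Y|^2+|\nabla Y|^2),
\]
with coefficients that are small in $C^2$. Let $\mathcal L$ be the corresponding linear operator on $M$, which is the linearized minimal surface system, and let $\mathcal L^*$ be its formal adjoint. Put $\nu(\psi)=\int Y\cdot\psi(x)\,d\|T\|$. Integrating by parts and using $\int_{\Cb_3}|\nabla Y|^2\le CH^2$, we find
\[
|\nu(\mathcal L^*\zeta)|\le CH^2\|\zeta\|_{C^2}\qquad\text{for }\zeta\in C_c^2(B_3;\R^n).
\]

Let $G$ be the inverse of $\mathcal L^*$ on $B_3$ with zero boundary values. Let $\chi\in C^\infty_c(B_3)$ equal $1$ on $B_{5/2}$. For $\psi\in C^1_c(B_2;\R^n)$, the choice $\zeta=\chi G\psi$ gives
\[
\nu(\psi)=-\nu([\mathcal L^*,\chi]G\psi)+O(H^2\|\psi\|_{C^1}).
\]
By interior estimates, the first term on the right is at most $CH\|\psi\|_{L^2}$. It vanishes if $\psi=\mathcal L^*\zeta$ with $\zeta$ compactly supported in $B_2$. It therefore equals $\int_Mq\cdot\psi$, where $\mathcal Lq=0$ and $\|q\|_{C^{2,1/2}(B_{3/2})}\le CH$.

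A scalar function $\psi\in C^1_c(B_2)$ with $\int_M\psi=0$ is the divergence on $M$ of a compactly supported field of $C^1$ norm at most $C\|\psi\|_{C^1}$. Extend this field independently of $Y$ and use it in the first variation of $T$. It follows that there is a constant $Q'\ge1$ with
\[
\int\psi\,d\|T\|=Q'\int_M\psi+O(H\|\psi\|_{C^1})\qquad\text{for all }\psi\in C^1_c(B_2).
\]
The implicit function theorem provides a minimal graph with $\|\varphi'-\varphi-q/Q'\|_{C^2(B_1)}\le CH^2$. It satisfies \eqref{e:center}.
\end{proof}

\begin{remark}\label{r:average}
Let rescalings $T_j$ of $T$ converge to $Q\llbracket\pi\rrbracket$, and let $v_j=(y-\varphi_j(x))/H_j$ be locally bounded with locally bounded energy on $T_j$. Suppose that the average-free parts of the slices of $v_j$ converge in measure to $u$, and that $\int v_j\cdot\psi(x)\,d\|T_j\|\to0$ for all test functions $\psi$. Then the slices themselves converge to $u$. Indeed, their barycenters are precompact in $L^1_{\rm loc}$ by the $BV$ estimate, and the second hypothesis forces the limit to vanish.
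\end{remark}

Fix $\delta_0>0$ so small that minimal graphs of slope at most $10\delta_0$ satisfy the usual interior estimates. For $p$ as in Theorem \ref{t:known}(c), define in adapted coordinates
\[
a(p,s)=\inf_\varphi\ \sup_{\spt T\cap\Cb_s}|y-\varphi(x)|,
\]
where $\varphi$ ranges over minimal graphs on $B_s$ of slope at most $\delta_0$. We have $a(p,s)\le Cs^{1+\mu}$. Hence nearly optimal graphs, rescaled to unit size, are $O(s^\mu)$ in $C^4(B_{1/2})$.

\begin{proposition}\label{p:width}
$\limsup_{s\to0}a(p,s)/h(p,s)<\infty$.
\end{proposition}

\begin{proof}
Otherwise the ratio is unbounded along the powers of $1/16$, by \eqref{e:potter} and the monotonicity of $a$. Selecting record values, we find $s_j\to0$ with
\[
h(p,s_j)=o(a(p,s_j)),\qquad a(p,s_j/16)\ge c\,a(p,s_j).
\]
Apply Lemma \ref{l:center} at scale $s_j/8$ to a nearly optimal graph, obtaining $\varphi_j'$. By Remark \ref{r:average} with $u=0$, the functions $(y-\varphi_j')/a(p,s_j)$ tend to zero in measure. By \eqref{e:moser} they tend to zero uniformly on $\spt T\cap\Cb_{s_j/16}$. This contradicts the second inequality.
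\end{proof}

Let $Z\subset\mathfrak F_Q(T)\cap\{\mathrm I>1\}$. We call $Z$ \emph{$\alpha'$-uniform} if it lies in one chart, its tangent planes are within angle $\delta_0$ of one another, and for some $j$
\[
a(p,s)\le j(s/s')^{\alpha'}h(p,s')\qquad\text{for all }p\in Z,\ s\le s'\le1/j .
\]
The points of degree larger than $\max\{1,\alpha'\}$ form a countable union of such sets. Suppose $0\in Z$, $p\in Z$ and $|p|\le R$, with $R$ small. Proposition \ref{p:width} at $0$ bounds the diameters of the fibers used to define $h(p,R)$, so $h(p,R)\le Ch(0,R)$. Consequently
\begin{equation}\label{e:uniform}
a(p,s)\le C(s/R)^{\alpha'}h(0,R)\qquad\text{for }s\le R .
\end{equation}

\begin{proposition}\label{p:cyl}
Let $S$ be an $(m-2)$-dimensional $C^1$ submanifold. For $\Hm$-a.e.\ $p\in S\cap\mathfrak F_Q(T)$, every fine blow-up at $p$ is invariant under translations along $V=T_pS$.
\end{proposition}

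\begin{proof}
Almost every $p$ has degree $\alpha>1$ and, for each rational $\alpha'<\alpha$, is a point of density one of an $\alpha'$-uniform subset of $S$. Here and below densities refer to outer measure. By \eqref{e:uniform}, any fine blow-up $u$ at $p$ satisfies $|u(x)|\le C|x-t|^{\alpha'}$ near each $t\in V$. Its frequency at $t$ is thus at least $\alpha$. An $\alpha$-homogeneous Dir-minimizer is invariant in the direction of any such point, by the rigidity in the monotonicity of the frequency \cite{DSQ}.
\end{proof}

At such a point write $x=(t,z)\in V\times\mathbb C$. The sheets of $u$ have the form $\operatorname{Re}(cz^\alpha)$ with $c\in\mathbb C^n$. Since the singular set of $u$ has codimension at least two, two sheets either coincide or are disjoint away from $V$. The number $\alpha$ is rational, with denominator $q\le Q$, and each nonzero sheet closes up after exactly $q$ turns around $V$. In particular
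\begin{equation}\label{e:gap}
\alpha\ge1+1/Q .
\end{equation}

\section{The Laplacian near a reduced point}\label{s:laplace}

Call a reduced point \emph{good} if its tangent cone consists of distinct planes with a spine $V$ as in Theorem \ref{t:known}(a), or if it is flat and all its fine blow-ups are invariant along an $(m-2)$-dimensional subspace $V$. Almost every reduced point is good.

We attach a \emph{model} $\X$ to each blow-up at a good point. In the first case $\X$ is the union of the planes with $V$ removed. In the second it is the graph of $u$ over $\pi\setminus V$, with the metric pulled back from $\pi$. In both cases $\X=V\times\mathcal C$, where $\mathcal C$ is a disjoint union of punctured flat cones of angles $2\pi q_l$, with $\sum q_l=Q$. We use polar coordinates $(\rho,\vartheta)$ on $\mathcal C$. The norms of Section \ref{s:prelim} have an obvious meaning on $\X$ for balls centered on $V$.

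Consider a harmonic function on $\X$ with finite energy on bounded sets. Since $V$ has zero capacity, separation of variables expands it into homogeneous terms
\begin{equation}\label{e:modes}
\rho^\beta e^{\pm\mathrm i\beta\vartheta}\,\mathsf P(t,\rho^2),\qquad\beta\in q_l^{-1}\mathbb N_0 .
\end{equation}
Each term lives on one component, and the polynomial $\mathsf P$ is determined by $\mathsf P(t,0)$. All homogeneities are nonnegative rational numbers, and terms of different homogeneity are orthogonal on balls centered at $0$.

\begin{lemma}\label{l:compact}
Let $p$ be good, and let $T_j$ be the rescalings of $T$ at $p$ by $s_j\downarrow0$. Let $w_j$ and $\Delta w_j$ be locally bounded in $L^2(\|T_j\|)$ and $L^{2_*}(\|T_j\|)$ respectively. Along a subsequence there are a model $\X$ and a function $w$ on $\X$, with finite energy on bounded sets, such that:
\begin{itemize}
\item[(i)] $w_j\to w$ in measure on each sheet, and the integrals of $w_j$ and $w_j^2$ over balls converge;
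\item[(ii)] on each sheet, $\Delta w$ is the weak limit of $\Delta w_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small ball $B$ in one sheet of $\X$, and let $\pb$ be the projection onto the plane of that sheet. We first construct functions $\chi_j$ with values in $[0,1]$ which select the sheet and satisfy
\begin{equation}\label{e:chi}
\int_{\pb^{-1}(B)}|\nabla\chi_j|^2\,d\|T_j\|\to0 .
\end{equation}
By selecting the sheet we mean that, outside a set of vanishing measure, $\chi_j$ is the indicator function of a multiplicity-one graph over $B$ which converges to it. In the non-flat case such functions exist by Allard's theorem.

In the flat case, Proposition \ref{p:width}, Lemma \ref{l:center} and Remark \ref{r:average} give bounded functions $v_j=(y-\varphi_j)/H_j$ whose slices converge in measure to $u$. They have bounded energy, and $\Delta v_j\to0$ in $L^2$. Near $\overline B$ the map $u$ consists of $Q$ disjoint harmonic sheets $u_l$. For a cut-off $\zeta(x)\ge0$ supported there,
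\[
\int\zeta|\nabla v_j|^2=\frac12\int|v_j|^2\Delta\zeta-\int\zeta\,v_j\cdot\Delta v_j
\ \longrightarrow\ \int\zeta|Du|^2 .
\]
Choose a smooth $\Psi(x,v)\in\R^m$ with $\Psi^i=(v-u_l(x))\cdot\partial_iu_l(x)$ near the graph of each $u_l$, and put $G_j=D_v\Psi(x,v_j)$. The first variation of $T_j$ along $\zeta\Psi(x,v_j)$ gives $\int\zeta\langle\nabla v_j,G_j\rangle\to\int\zeta|Du|^2$. We also have $\int\zeta|G_j|^2\to\int\zeta|Du|^2$. Therefore
\[
\int\zeta|\nabla v_j-G_j|^2\to0 .
\]
Since $G_j$ is bounded, the energy of $v_j$ on sets of vanishing measure tends to zero. Hence $\chi_j=\chi(v_j-u_l(x))$ satisfies \eqref{e:chi}, where $\chi$ is a cut-off with small support that equals $1$ near $0$.

By \eqref{e:cacc}, $\nabla w_j$ is locally bounded in $L^2$ and $w_j$ in $L^{2^*}$. By the $BV$ estimate, the functions $\langle T_j,\pb,x\rangle(\chi_jw_j)$ subconverge in $L^1(B)$. Their limits define $w$. The $L^{2^*}$ bound excludes concentration on the exceptional sets and near $V$, which proves (i).

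For $\zeta\in C^\infty_c(B)$, stationarity and \eqref{e:chi} give
\begin{align*}
\int w\,\partial_i\zeta&=-\lim_j\int\chi_j\zeta\,\langle\nabla w_j,e_i\rangle\,d\|T_j\|,\\
\int w\,\Delta\zeta&=\lim_j\int\chi_j\zeta\,\Delta w_j\,d\|T_j\| .
\end{align*}
The first identity gives the energy bound, and the second gives (ii).
\end{proof}

\begin{lemma}\label{l:scales}
Let $p$ be good and let $b\in\R$ be irrational. There are $s_0,C>0$ such that, for all $w\in C^2$ and all $0<s_1\le s\le s_2\le s_0$,
\[
s^{-b}\|w\|_{p,s}\le C\Big(s_1^{-b}\|w\|_{p,s_1}+s_2^{-b}\|w\|_{p,s_2}
+\sup_{s_1\le\sigma\le s_2}\sigma^{-b}[\Delta w]_{p,\sigma}\Big).
\]
The same holds with $\osc$ in place of $\|\cdot\|$ throughout.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $s_2\to0$ and $C\to\infty$. Choose $s$ maximizing the left side, rescale by $s$, and normalize so that $\|w\|_{p,s}=1$. Then $s_2/s\to\infty$. Lemma \ref{l:compact} gives a harmonic function $w$ on a model, with $\|w\|_{0,1}=1$.

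If $s_1/s$ does not tend to zero, then $w$ vanishes on a ball centered at $0$, hence everywhere by analyticity. If $s_1/s\to0$, then $\|w\|_{0,\sigma}\le\sigma^b$ for all $\sigma>0$, and $w=0$ by \eqref{e:modes}. Both cases are impossible. For $\osc$, subtract the mean over $\Bb_s(p)$ and argue in the same way.
\end{proof}

\section{Directions in which the current is very flat}\label{s:flat}

From now on $g\in\mathscr R$, and we assume that the reduced points of density $Q$ are not $\Hm$-null.

\subsection{Parameters}

By countable subadditivity there is a set $Z$ of good points of density $Q$, of positive outer measure and contained in an $(m-2)$-dimensional $C^1$ submanifold $S$, for which one of the following holds.
\begin{itemize}
\item \emph{Non-flat case.} All points of $Z$ are non-flat. We set $\alpha=1$.
\item \emph{Flat case.} All points of $Z$ are flat, have the same degree $\alpha$, and satisfy the conclusion of Proposition \ref{p:cyl}. Moreover $Z$ is $(\alpha-1)$-uniform.
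\end{itemize}
Put
\[
L=4+4(m+3)Q,\qquad \ell=(L+1)(k+1).
\]
Fix irrational numbers $\lambda_0\in(\alpha-\frac35,\alpha-\frac25)$ and $b'\in(\frac12,\frac34)$. Let $\lambda_j=\lambda_0+j$ and $K=\lambda_{\ell+1}$. We say that $\alpha$ is \emph{high} if $\alpha\ge\ell+6$, and \emph{low} otherwise. Fix an irrational number $b$ with
\[
b\in(\alpha-\ell-4,\ \alpha-\ell-3)\ \text{ if $\alpha$ is high},\qquad
b\in(-\tfrac18,0)\ \text{ if $\alpha$ is low}.
\]
In both cases
\begin{equation}\label{e:window}
b<\lambda_0,\qquad K-b\le2\ell+7 .
\end{equation}

Shrinking $Z$, we may assume that Lemma \ref{l:scales} holds for $b$ and $b'$ with the same constants at all points of $Z$. Choose a point of density one of $Z$, and adapted coordinates there. Let $V=T_0S$. In the non-flat case $V$ is the spine, by upper semicontinuity of the density. Along any sequence of scales tending to zero, every point of $V$ is a limit of rescaled points of $Z$.

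Fix $\gamma\in\mathscr T$; it will be specified in Section \ref{s:proof}. For each $i$ take $\varrho$ and $g_0$ from \eqref{e:rough}, and define $r$ and $\eta$ by
\[
\varrho=r^{L+1},\qquad\eta=\varrho^{k+1}=r^\ell .
\]
\emph{We rescale so that $r^L$ becomes the unit of length.} Then $g=e^{2\phi}\tilde g$, where
\[
\phi(X)=\eta\,\gamma_\omega(X/r),\qquad\gamma_\omega(X)=\sum_a\cos(\theta_a\cdot X+\omega_a),
\]
and the phases $\omega_a$ depend on $i$. For any fixed $J$ and all large $i$ we have, on bounded sets,
\begin{equation}\label{e:metric}
\|g_0-\delta\|_{C^J}\le r,\qquad\|\tilde g-g_0\|_{C^4}\le r^J .
\end{equation}
All limits below are taken as $i\to\infty$, along subsequences. Constants $C$ and $c$ may depend on everything except $i$. \emph{Bounds on dimensions of subspaces will depend only on $m,k,Q$.}

Let $s_*=r^2$ if $\alpha$ is high and $s_*=0$ if $\alpha$ is low. A pair $(p,s)$ is \emph{admissible} if $p\in Z$, $|p|\le1$, $s>0$ and $s_*\le s\le1$. For any pair $(p,s)$ we write
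\[
R=\max\{|p|,s,r\},\qquad W_\lambda=R^\lambda(s/R)^b .
\]

\subsection{The height function and its equation}

In the non-flat case set $Y=X\in\R^{m+n}$, $\mathsf h(R)=R$ and $A=1$.

In the flat case let $\mathsf h(R)$ be $h(0,\cdot)$ in the new units, and let $A=\mathsf h(1)$. By \eqref{e:potter}, \eqref{e:gap} and the choice of $L$,
\begin{equation}\label{e:A}
A\le r^{L(\alpha-1)/2}\le r^{2(\alpha+m+2)}.
\end{equation}
Proposition \ref{p:width} and Lemma \ref{l:center} give a $g$-minimal graph $\varphi$ on $B_{100}$ with $\|\varphi\|_{C^4}\le r^c$. We may assume $c\le1$. The function $Y=y-\varphi(x)\in\R^n$ satisfies $|Y|\le CA$ on $\spt T$, and
\begin{equation}\label{e:weak}
\Big|\int Y\cdot\psi(x)\,d\|T\|\Big|\le CA^2\|\psi\|_{C^1}\qquad\text{for }\psi\in C^1_c(B_{100};\R^n).
\end{equation}

In both cases, for $r\le R\le1$,
\begin{equation}\label{e:h}
\begin{gathered}
cAR^{\alpha+1/10}\le\mathsf h(R)\le CA\min\{R,R^{\alpha-1/10}\},\\
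\mathsf h(R)\le C(R/r)^{\alpha+1}\mathsf h(r).
\end{gathered}
\end{equation}

\begin{lemma}\label{l:base}
For $p\in Z$ with $|p|\le1$, and for $r^2\le s\le1$,
\begin{equation}\label{e:base1}
\sup_{\spt T\cap\Bb_{4s}(p)}|Y|\le C\mathsf h(R)(s/R)^{\alpha-1}.
\end{equation}
Consequently, with $H=\mathsf h(R)(s/R)^{\max\{b,0\}}$, every admissible pair satisfies
\begin{equation}\label{e:base2}
\|Y\|_{p,4s}+s\|\nabla Y\|_{p,2s}\le CH\le CAW_{\lambda_0}.
\end{equation}
In the flat case $Y/\mathsf h(r)$, rescaled by $r$, converges in measure to a fine blow-up $u$.
\end{lemma}

\begin{proof}
The non-flat case is immediate. In the flat case, by \eqref{e:uniform}, the support of $T$ over $B_{20s}(\pb(p))$ lies within distance $Ce$ of a minimal graph $\varphi_s$ of small slope, where $e=\mathsf h(R)(s/R)^{\alpha-1}$. By \eqref{e:A} and \eqref{e:h},
\[
A^2s^{-m-1}\le As^{\alpha+1}\le Ce .
\]
The difference $q=\varphi_s-\varphi$ solves a homogeneous linear elliptic system, with scale-invariant interior estimates. Use $\psi=\zeta^2q$ in \eqref{e:weak}, where $\zeta$ is a cut-off, and recall that $\pb_\sharp\|T\|\ge dx$. Writing $\mathsf m(\sigma)=\sup_{B_{\sigma s}(\pb(p))}|q|$, we obtain
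\[
\mathsf m(\sigma)^2\le C(\sigma'-\sigma)^{-C}\,e\,\mathsf m(\sigma')\qquad\text{for }5\le\sigma<\sigma'\le10 .
\]
The usual iteration gives $\mathsf m(5)\le Ce$, which proves \eqref{e:base1}.

Estimate \eqref{e:base2} follows from \eqref{e:base1} and \eqref{e:moser}; for low $\alpha$ one uses \eqref{e:base1} with $s=R$. The last assertion follows from Remark \ref{r:average}, because $A^2r^{-m-1}=o(\mathsf h(r))$.
\end{proof}

For a subspace $E$ of the target of $Y$, let $Y_E^\perp$ be the component of $Y$ orthogonal to $E$. The next lemma says that the smooth part of the metric couples $E$ to a bounded number of further directions, up to a negligible error.

\begin{lemma}\label{l:equation}
We can write $\Delta Y=F_1+F_2$ with the following properties.
\begin{itemize}
\item[(i)] Every subspace $E$ is contained in a subspace $E'$ with
\[
\dim E'\le\dim E+(\ell+1)(m+\dim E)^{\ell+2}
\]
such that, for unit vectors $\xi\perp E'$ and on admissible balls $\Bb_s(p)$,
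\[
|\xi\cdot F_1|\le C\big(|Y_E^\perp|+|\nabla Y_E^\perp|\big)+CR^\ell\big(|Y|+|\nabla Y|\big).
\]
\item[(ii)] For admissible pairs, $[F_2]_{p,s}\le C\eta(R/r)^2(s/R)^{7/8}H$.
\item[(iii)] After rescaling by $r$, the function $r^2F_2/(\eta\mathsf h(r))$ converges weakly on each sheet of the model. The limit is $m\,D_y^2\gamma_\omega(x,0)\,u$ in the flat case and $m\,D\gamma_\omega(X)$ in the non-flat case, where $\omega$ now denotes the limit of the phases.
\end{itemize}
\end{lemma}

\begin{proof}
The formula for the Hessian under a conformal change gives
\begin{equation}\label{e:conformal}
\Delta Y=\Hess_{\tilde g}Y:P-2\langle\nabla\phi,\nabla Y\rangle+\mathcal W,
\qquad\mathcal W=m\,g(d\phi,dY).
\end{equation}
Note that $\mathcal W$ depends only on the position.

\emph{Flat case: the decomposition.} Let $\varphi_0$ be the small $g_0$-minimal graph on $B_{99}$ with the same boundary values as $\varphi$, and put $\varphi_1=\varphi-\varphi_0$. By \eqref{e:metric} and Schauder theory, $\varphi_0$ has uniform interior bounds of any fixed order. For any fixed $\kappa\in(0,1)$,
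\[
\|\varphi_1\|_{C^{2,\kappa}}\le C\|g-g_0\|_{C^{1,\kappa}}\le C\eta r^{-1-\kappa}.
\]
Let $\mathcal S$ be the array of components of $\Hess_{g_0}(y-\varphi_0)$ in the coordinates $(x,y-\varphi_0(x))$. It is uniformly smooth. We have $\Hess_{\tilde g}Y=-D^2\varphi-dY\circ\tilde\Gamma$, where $\tilde\Gamma$ denotes the Christoffel symbols of $\tilde g$. Those of $g_0$ are $O(r)$ together with their derivatives. Hence, in the coordinates $(x,Y)$,
\[
\Hess_{\tilde g}Y=\mathcal S(x,Y)-D^2\varphi_1(x)+\mathcal E,\qquad
|\mathcal E|+|\partial_Y\mathcal E|\le C\eta r^{-\kappa}.
\]
The right side of \eqref{e:conformal} vanishes on the graph of $\varphi$. Subtracting this identity, we obtain $\Delta Y=F_1+F_2$ with
\begin{align*}
F_1&=\mathcal S(x,Y):P-\mathcal S(x,0):\hat P-2\langle\nabla\phi,\nabla Y\rangle,\\
F_2&=\mathcal W(x,Y)-\mathcal W(x,0)+F_3,
\end{align*}
where $F_3$ collects the contributions of $D^2\varphi_1$ and $\mathcal E$.

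\emph{Proof of (i).} Let $E'$ be spanned by $E$ and by the vectors $D^l\mathcal S(0)[e_1,\dots,e_{l+2}]$, with $0\le l\le\ell$ and $e_1,\dots,e_{l+2}\in\R^m\times E$. Let $\Pi$ be the projection onto $\R^m\times E$. The components of $P$ are the scalar products of the gradients of the coordinates, so $|P-\Pi P\Pi|\le C|\nabla Y_E^\perp|$. Replacing $(x,Y)$ and $P$ by their projections therefore costs at most $C(|Y_E^\perp|+|\nabla Y_E^\perp|)$.

The restriction of $\xi\cdot\mathcal S$ to $\R^m\times E$, in both the point and the arguments, vanishes to order $\ell+1$ at $0$. Together with its first derivatives it is thus $O(R^\ell)$ on the ball in question. Since $\hat P=\Pi\hat P\Pi$, the remaining difference is at most $CR^\ell(|Y|+|\nabla Y|)$ by \eqref{e:Y}. Finally $|\xi\cdot\langle\nabla\phi,\nabla Y\rangle|\le C|\nabla Y_E^\perp|$, because $\xi\perp E$.

\emph{Proof of (ii) and (iii).} The tensor $D^2\varphi_1$ pairs only with the horizontal block $P^{xx}$. For the Euclidean metric, this block has zero differential at the horizontal plane. In the coordinates $(x,Y)$ the metric is $Cr^c$-close to the Euclidean one, so
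\[
|P^{xx}-\hat P^{xx}|\le C(|Y|+r^c|\nabla Y|+|\nabla Y|^2).
\]
It follows that
\[
|F_3|\le C\eta r^{-1-\kappa}\big(|Y|+r^c|\nabla Y|+|\nabla Y|^2\big).
\]
Let $\varepsilon_1=\min\{\frac18,\frac2m\}$. Since $|\nabla Y|\le C$, $2/2_*=1+\frac2m$ and $H\le CAR$, we have
\[
\big[|\nabla Y|^2\big]_{p,s}\le Cs^2\|\nabla Y\|_{p,s}^{1+\varepsilon_1}
\le CsH\,A^{\varepsilon_1}(R/s)^{1/8}.
\]
Choose $\kappa<\min\{c,\varepsilon_1\}$. By \eqref{e:A} and \eqref{e:base2},
\[
[F_3]_{p,s}\le o(1)\,\eta(R/r)^2(s/R)^{7/8}H .
\]
Moreover
\[
\partial_Y\mathcal W=m\eta r^{-2}\big(D^2_y\gamma_\omega(X/r)+o(1)\big).
\]
This gives (ii). It also gives (iii), by the last assertion of Lemma \ref{l:base} and because $|y|/r\to0$ on $\spt T$ within distance $O(r)$ of the origin.

\emph{Non-flat case.} Take $\mathcal S=\Hess_{g_0}X$ and $F_1=\mathcal S(X):P-2\langle\nabla\phi,\nabla X\rangle$. The proof of (i) is the same, with $E$ in place of $\R^m\times E$; here one uses $|\nabla X|\ge c$. The remainder is $F_2=m\eta r^{-1}(D\gamma_\omega(X/r)+o(1))$, which satisfies (ii) and (iii).
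\end{proof}

\subsection{Counting directions}

\begin{lemma}\label{l:count}
Let $\lambda\in\{\lambda_1,\dots,\lambda_{\ell+1}\}$ and $\tilde A\ge A$. Let $\mathcal F$ be a subspace such that
\[
[\xi\cdot\Delta Y]_{p,s}\le C\tilde AW_\lambda
\]
for all unit $\xi\in\mathcal F$ and all admissible pairs. Both $\tilde A$ and $\mathcal F$ may depend on $i$. Then $\mathcal F$ has a subspace of codimension at most $D=2Q(2\ell+8)^{m-1}$ whose unit vectors satisfy
\[
\|\xi\cdot Y\|_{p,s}+s\|\nabla(\xi\cdot Y)\|_{p,s}\le C\tilde AW_\lambda
\]
for all admissible pairs.
\end{lemma}

\begin{proof}
For a unit vector $\xi\in\mathcal F$ put $w=\xi\cdot Y$ and
\[
\mathcal N(\xi)=\frac{\|w\|_{0,r}}{\tilde Ar^\lambda}.
\]
We claim that all admissible pairs satisfy
\begin{equation}\label{e:N}
\|w\|_{p,s}\le C(1+\mathcal N(\xi))\,\tilde AW_\lambda .
\end{equation}
For $p=0$ and $s\ge r$ this is Lemma \ref{l:scales} on $[r,1]$ with exponent $\lambda$. By inclusion of balls, and by \eqref{e:base2} for radii comparable to $1$, it follows whenever $s\ge\max\{|p|,r\}$.

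For smaller $s$ we have $R=\max\{|p|,r\}$, and we apply Lemma \ref{l:scales} at $p$ with exponent $b$ and $s_2=R$. If $\alpha$ is low, then $b<0$ and the term at $s_1$ tends to zero as $s_1\to0$. If $\alpha$ is high we take $s_1=r^2$. Since $K+b\le2\alpha-2$, estimate \eqref{e:base1} gives
\[
\|w\|_{p,r^2}\le CAr^{2\alpha-2}\le CAr^{K+b}\le C\tilde AR^\lambda(r^2/R)^b .
\]
This proves \eqref{e:N}.

The function $\mathcal N^2$ is a quadratic form on $\mathcal F$. By \eqref{e:N} and \eqref{e:cacc}, it suffices to show that its $(D+1)$-st largest eigenvalue stays bounded. Suppose not. Take eigenvectors for the $D+1$ largest eigenvalues, divide the corresponding functions $w$ by $\|w\|_{0,r}$, and rescale by $r$. By Lemma \ref{l:compact} they converge to $D+1$ harmonic functions on one model, orthonormal on the unit ball.

By \eqref{e:N} these functions have growth of order at most $\lambda$. Since $s_*/r\to0$ and the rescalings of $Z$ fill $V$, they also satisfy $\|w\|_{t,s}=O(s^b)$ as $s\to0$, for every $t\in V$. They are therefore finite sums of terms \eqref{e:modes} with $b\le\beta\le\lambda$ and $\deg\mathsf P(\cdot,0)\le\lambda-b$. These terms span a space of dimension at most $2Q(\lambda-b+1)^{m-1}$. By \eqref{e:window} this is at most $D$, a contradiction.
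\end{proof}

The lower bound $\beta\ge b$ is what makes $D$ independent of $\alpha$.

\begin{proposition}\label{p:direction}
There is $n_0(m,k,Q)$ such that the following holds if $n\ge n_0$. There are a model $\X$ at $0$, phases $\omega$, a unit vector $\xi$, and a function $w$ on $\X$ of polynomial growth in $L^2$, such that
\begin{equation}\label{e:limit}
\Delta w=\begin{cases}m\,\xi\cdot D_y^2\gamma_\omega(x,0)\,u&\text{in the flat case},\\
m\,\xi\cdot D\gamma_\omega(X)&\text{in the non-flat case},\end{cases}
\end{equation}
and
\begin{equation}\label{e:holder}
\osc_{t,s}w\le C(1+|t|)^Ks^{b'}\qquad\text{for all }t\in V,\ 0<s\le1 .
\end{equation}
\end{proposition}

\begin{proof}
We construct subspaces $E_0,\dots,E_\ell$, with dimensions bounded in terms of $m,k,Q$, such that
\begin{equation}\label{e:induction}
\|Y_{E_j}^\perp\|_{p,s}+s\|\nabla Y_{E_j}^\perp\|_{p,s}\le CAW_{\lambda_j}
\end{equation}
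for all admissible pairs. By \eqref{e:base2} we can take $E_0=\{0\}$. Given $E_j$ with $j\le\ell$, let $E_j'$ be as in Lemma \ref{l:equation}. For unit $\xi\perp E_j'$,
\begin{equation}\label{e:F1}
[\xi\cdot F_1]_{p,s}\le C(s/R)\,AW_{\lambda_{j+1}}.
\end{equation}
By \eqref{e:h} and $\eta=r^\ell$, we have $\eta(R/r)^2\mathsf h(R)\le CAR^{\lambda_\ell}$. Hence $[F_2]_{p,s}\le CAW_{\lambda_\ell}$. If $j<\ell$, Lemma \ref{l:count} applies to $(E_j')^\perp$ with $\lambda=\lambda_{j+1}$ and $\tilde A=A$. We let $E_{j+1}$ be the orthogonal complement of the subspace it provides.

For the last step put $\tilde A=\eta\mathsf h(r)r^{-K}$. By \eqref{e:h}, $\tilde A\ge cAr^{-3/10}$, so $A=o(\tilde A)$. Since $K\ge\alpha+3$, Lemma \ref{l:equation}(ii) gives
\begin{equation}\label{e:F2}
[F_2]_{p,s}\le C\tilde AR^K(s/R)^{7/8+\max\{b,0\}}.
\end{equation}
By \eqref{e:F1} with $j=\ell$ and \eqref{e:F2}, Lemma \ref{l:count} applies to $(E_\ell')^\perp$ with $\lambda=K$. The resulting subspace has codimension bounded in terms of $m,k,Q$ in the target of $Y$. We choose $n_0$ larger than this bound. Then there is a unit vector $\xi\perp E'_\ell$ with
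\[
\|\xi\cdot Y\|_{p,s}\le C\tilde AW_K .
\]

We also have
\begin{equation}\label{e:osc}
\osc_{p,s}(\xi\cdot Y)\le C\tilde AR^K(s/R)^{b'}.
\end{equation}
If $\alpha$ is high, this is clear because $b>b'$. If $\alpha$ is low, then \eqref{e:F1} and \eqref{e:F2} give $[\xi\cdot\Delta Y]_{p,s}\le C\tilde AR^K(s/R)^{7/8}$. We apply Lemma \ref{l:scales} for $\osc$, with exponent $b'$ and $s_2=R$. The term at $s_1$ tends to zero as $s_1\to0$, because $\xi\cdot Y$ is a Lipschitz function on the ambient space and $b'<1$.

Now divide $\xi\cdot Y$ by $\tilde Ar^K=\eta\mathsf h(r)$, rescale by $r$, and apply Lemma \ref{l:compact}. We may assume that $\xi$ converges. The contribution of $F_1$ vanishes in the limit, by \eqref{e:F1} and $A=o(\tilde A)$. Thus Lemma \ref{l:equation}(iii) gives \eqref{e:limit}, and \eqref{e:osc} gives \eqref{e:holder}.
\end{proof}

\section{Proof of the main results}\label{s:proof}

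It remains to choose $\gamma$ so that \eqref{e:limit} and \eqref{e:holder} are incompatible. Let $\mathsf K_\beta$ be the modified Bessel function of the second kind.

\begin{lemma}\label{l:green}
Let $w$ on $\X=V\times\mathcal C$ have polynomial growth in $L^2$ and satisfy \eqref{e:holder}. Suppose that
\[
\Delta w=\sum_a\operatorname{Re}\big(e^{\mathrm i\tau_a\cdot t}G_a\big),
\]
where the sum is finite, the functions $G_a$ on $\mathcal C$ are polynomially bounded, and the vectors $\pm\tau_a\in V$ are nonzero and pairwise distinct. Let $\chi(\vartheta)$ be a function on the link of $\mathcal C$ with total integral zero and $-\chi''=\beta^2\chi$, where $0\le\beta\le\frac12$. Then, for every $a$,
\[
\int_{\mathcal C}\mathsf K_\beta(|\tau_a|\rho)\,\chi\,G_a=0 .
\]
\end{lemma}

\begin{proof}
Choose $\zeta\in C^\infty_c(V\setminus\{0\})$ which equals $1$ at $\tau_a$ and vanishes at all the other vectors $\pm\tau_{a'}$. The function
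\[
\Phi=\chi(\vartheta)\int_V\zeta(\tau)\,\mathsf K_\beta(|\tau|\rho)\,e^{-\mathrm i\tau\cdot t}\,d\tau
\]
is harmonic on $\X$. For every $N$ it satisfies
\[
|\Phi|+\rho|D\Phi|\le C_N\rho^{-1/2}(1+|t|+\rho)^{-N}.
\]
Let $\psi_s(\rho)$ be a standard cut-off which vanishes for $\rho\le s$ and equals $1$ for $\rho\ge2s$. Then $\int\psi_s\Phi\,\Delta w=\int w\,\Delta(\psi_s\Phi)$.

The function $\Delta(\psi_s\Phi)$ is $\chi$ times a function of $(t,\rho)$. It is supported in $\{s\le\rho\le2s\}$ and bounded by $C_Ns^{-5/2}(1+|t|)^{-N}$. Divide $V$ into cubes of side $s$. Since $\chi$ has integral zero, we may subtract a constant from $w$ over each cube. By \eqref{e:holder},
\[
\Big|\int w\,\Delta(\psi_s\Phi)\Big|\le Cs^{b'-1/2}\to0 .
\]
Hence $\int\Phi\,\Delta w=0$. Fourier inversion in $t$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We continue under the hypothesis of Section \ref{s:flat}, with $n\ge n_0$. For a frequency $\theta$, let $\tau$ be its restriction to $V$. Since $\dim V\ge1$, we can fix a dense set $\mathcal D$ of frequencies, rational in the original chart, for which the vectors $\pm\tau$ are nonzero and pairwise distinct.

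\emph{Flat case.} Write $\theta=(\tau,\sigma,\theta^y)\in V\times\R^2\times\R^n$. Let $q$ be the denominator of $\alpha$, let $l$ be an integer nearest to $\alpha$, and put $\beta=|\alpha-l|\le\frac12$. Let $\mathcal C_q$ be the $q$-fold covering of the punctured plane. For $c\in\mathbb C^n$ and $\tau\ne0$ define
\[
\mathfrak c(\theta,c)=\int_{\mathcal C_q}\mathsf K_\beta(|\tau|\rho)\,
e^{-\mathrm i(\alpha-l)\vartheta}\ \theta^y\!\cdot\operatorname{Re}(cz^\alpha)\ e^{\mathrm i\sigma\cdot z}.
\]
Summing over the sheets shows that, as a function of $\sigma$, this is the Fourier transform of an integrable function on $\R^2$. The $l$-th angular Fourier coefficient of that function is
\[
\tfrac q2\,(\theta^y\cdot c)\,\rho^\alpha\,\mathsf K_\beta(|\tau|\rho).
\]
So if $\theta^y\cdot c\ne0$, then $\mathfrak c(\theta,c)\neq0$ for some $\sigma$.

It follows that for each pair of unit vectors $(c,\xi)\in\mathbb C^n\times\R^n$ there is $\theta\in\mathcal D$ with $(\xi\cdot\theta^y)\,\mathfrak c(\theta,c)\ne0$. By compactness, finitely many frequencies $\theta_a\in\mathcal D$ suffice for all pairs. We choose $\gamma=\sum_a\cos(\theta_a\cdot X)$. This choice depends only on the base point, and is made before the scales are selected.

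Let $w,\xi,u$ be given by Proposition \ref{p:direction}. Equation \eqref{e:limit} has the form required in Lemma \ref{l:green}, with
\[
G_a=-m\,e^{\mathrm i\omega_a}(\xi\cdot\theta_a^y)(\theta_a^y\cdot u)\,e^{\mathrm i\sigma_a\cdot z}.
\]
If $q\ge2$, then $u$ has a component $\operatorname{Re}(cz^\alpha)$ with $c\ne0$, defined on a copy of $\mathcal C_q$. We take $\chi=e^{-\mathrm i(\alpha-l)\vartheta}$ on that component and $\chi=0$ on the others. If $q=1$, two sheets of $u$ differ by $\operatorname{Re}(cz^\alpha)$ with $c\ne0$. We take $\chi=1$ on the first, $\chi=-1$ on the second, and $\chi=0$ on the others.

In either case Lemma \ref{l:green} gives $(\xi\cdot\theta^y_a)\,\mathfrak c(\theta_a,c)=0$ for every $a$. This contradicts the choice of $\gamma$.

\emph{Non-flat case.} Let $P_1$ and $P_2$ be two planes of the tangent cone. For each unit vector $\xi$ there is $\theta\in\mathcal D$ such that $\xi\cdot\theta\ne0$ and the restrictions $\theta^{(1)},\theta^{(2)}$ of $\theta$ to $P_1,P_2$ have different norms. Again finitely many $\theta_a$ suffice, and they define $\gamma$.

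Now $G_a=\mathrm im\,e^{\mathrm i\omega_a}(\xi\cdot\theta_a)e^{\mathrm i\theta_a\cdot z}$ for $z\in\mathcal C\subset V^\perp$. Take $\beta=0$, and let $\chi$ equal $1$ on $P_1$, $-1$ on $P_2$, and $0$ elsewhere. We have
\[
\int_{\R^2}\mathsf K_0(|\tau||z|)\,e^{\mathrm i\sigma\cdot z}\,dz=\frac{2\pi}{|\tau|^2+|\sigma|^2}.
\]
Hence Lemma \ref{l:green} gives
\[
(\xi\cdot\theta_a)\big(|\theta_a^{(1)}|^{-2}-|\theta_a^{(2)}|^{-2}\big)=0\qquad\text{for every }a,
\]
which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
By Theorem \ref{t:known}, almost every singular point of density less than three has density two. It either has two distinct planes as its unique tangent cone, or is flat with degree larger than one. A nonzero average-free two-valued Dir-minimizer takes two distinct values almost everywhere. So almost every such point is reduced, and Theorem \ref{t:main} applies with $Q=2$. The last assertion follows from the upper semicontinuity of the density.
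\end{proof}

\begin{proof}[Proof of Corollary \ref{c:classical}]
By Proposition \ref{p:cyl} and the discussion after it, at almost every such point each fine blow-up contains a nonzero component with $q\ge\max\{2,Q-1\}$ distinct sheets. At most one sheet remains. It is single-valued, harmonic and homogeneous of non-integer degree, hence zero. The point is therefore reduced, and Theorem \ref{t:main} applies.
\end{proof}

\end{document}
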